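\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\theoremstyle{definition}
\newtheorem*{Def*}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The non-Abelian X-ray transform on nontrapping surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
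Let $(M,g)$ be a smooth compact nontrapping surface with strictly convex boundary. We prove that a $GL(N,\C)$-connection and a Higgs field on $M$ are determined up to gauge by their scattering data. Conjugate points are allowed, and nothing is assumed to be real-analytic. This removes the restriction to dimensions $\geq3$ from a theorem of Paternain, Salo, Uhlmann and Zhou. We also prove that the attenuated ray transform on such a surface is injective, up to its natural kernel, on tensors of every order. Both results have local and partial data versions. They follow from a Hartogs type extension theorem for first integrals of the geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold with boundary, $SM$ its unit sphere bundle, and $X$ the geodesic vector field. Throughout, smooth means $C^\infty$. A \emph{pair} $(A,\Phi)$ consists of a smooth $\C^{N\times N}$-valued 1-form $A$, the connection, and a smooth $\C^{N\times N}$-valued function $\Phi$, the Higgs field. We identify it with the function $\A(z,v)=A_z(v)+\Phi(z)$ on $SM$. Along a unit speed geodesic $\gamma:[0,\tau]\to M$ with both ends on $\p M$, let $P_\A$ solve
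\[
\dot P_\A+\A(\gamma,\dot\gamma)P_\A=0,\qquad P_\A(0)=\id .
\]
The matrices $C_{A,\Phi}(\gamma)=P_\A(\tau)$ form the \emph{scattering data}, or non-Abelian X-ray transform, of the pair. Two pairs have the same scattering data whenever
\begin{equation}\label{gauge}
B=G^{-1}dG+G^{-1}AG,\qquad \Psi=G^{-1}\Phi G,\qquad G|_{\p M}=\id
\end{equation}
for a smooth $GL(N,\C)$-valued function $G$. The inverse problem asks for the converse.

Paternain, Salo, Uhlmann and Zhou \cite[Theorem 1.1]{PSUZ} proved the converse when $\p M$ is strictly convex, $M$ carries a smooth strictly convex function, and $\dim M\geq3$. They single out the exclusion of surfaces as a drawback of their theorem. A compact surface with strictly convex boundary has a strictly convex function exactly when it is \emph{nontrapping}, meaning that every geodesic reaches the boundary. Our main result therefore supplies the missing case.

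\begin{thm}\label{main}
Let $(M,g)$ be a compact nontrapping surface with strictly convex boundary. If two pairs satisfy $C_{A,\Phi}=C_{B,\Psi}$, then \eqref{gauge} holds for a smooth map $G:M\to GL(N,\C)$.
\end{thm}

Together with \cite{PSUZ}, this gives a statement valid in all dimensions.

\begin{cor}\label{alldim}
Let $(M,g)$ be a compact manifold of dimension $\geq2$ with strictly convex boundary. If $M$ carries a smooth strictly convex function, for instance if its sectional curvature is non-negative, then every pair is determined by its scattering data up to the transformations \eqref{gauge}.
\end{cor}

Theorem \ref{main} was known for \emph{simple} surfaces, that is, under the further hypothesis that there are no conjugate points. This is due to Paternain, Salo and Uhlmann \cite{PSU12} for unitary pairs and to Paternain and Salo \cite{PS} in general. The nontrapping hypothesis cannot simply be omitted. If $M$ contains a flat cylinder $[-1,1]\times S^1$, then any scalar Higgs field $\Phi(t)\in C_c^\infty(-1,1)$ with integral zero has trivial scattering data.

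As in \cite{PSU12,PSUZ}, the nonlinear problem reduces to a linear one. The attenuated ray transform of $f\in C^\infty(SM,\C^N)$ is
\[
(I_\A f)(\gamma)=\int_0^\tau P_\A(t)^{-1}f(\gamma(t),\dot\gamma(t))\,dt .
\]
It vanishes if $f=(X+\A)u$ and $u=0$ over $\p M$. A function on $SM$ has \emph{degree $\leq m$} if on each fibre it is the restriction of a polynomial in $v$ of degree at most $m$. Degree $\leq-1$ means that the function is zero. For an open set $O\subset M$, let $\mathcal M_O$ be the set of geodesic segments in $O$ with both ends on $\p M$. We state the local result first.

\begin{thm}\label{local}
Let $(M,g)$ be a surface whose boundary is strictly convex at $z_0$, and let $O$ be an open neighbourhood of $z_0$ in $M$. There is a neighbourhood $O'\subset O$ of $z_0$ with the following property. Let $\A$ be a pair in $O$, let $f\in C^\infty(SO,\C^N)$ have degree $\leq m$, where $m\geq0$, and suppose that $I_\A f=0$ on $\mathcal M_O$. Then $f=(X+\A)u$ in $SO'$, where $u$ is smooth, has degree $\leq m-1$, and vanishes over $O'\cap\p M$.
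\end{thm}

The set $O'$ does not depend on $N$, $m$ or the pair. For $m=0$ the conclusion is that $f=0$ in $O'$. The global version uses the following notion from \cite{PSUZ}.

\begin{Def*}
A connected open set $U\subset M$ satisfies the \emph{foliation condition} if it carries a smooth function $\varphi$ with positive definite Hessian such that $\{\varphi\geq c\}$ is compact for every $c>\inf_U\varphi$.
\end{Def*}

\begin{thm}\label{global}
Let $(M,g)$ be a compact surface with strictly convex boundary and let $U\subset M$ satisfy the foliation condition. Let $\A$ be a pair in $U$ and let $f\in C^\infty(SU,\C^N)$ have degree $\leq m$. If $I_\A f=0$ on $\mathcal M_U$, then $f=(X+\A)u$, where $u\in C^\infty(SU,\C^N)$ has degree $\leq m-1$ and vanishes over $U\cap\p M$. If $M$ is nontrapping, one may take $U=M$.
\end{thm}

To our knowledge, Theorems \ref{local} and \ref{global} are new even for the ordinary X-ray transform of functions ($N=1$, $\A=0$, $m=0$). The case $\A=0$ of Theorem \ref{global} proves, for surfaces, the conjecture of \cite{PSU13} that the X-ray transform of a nontrapping manifold with strictly convex boundary is solenoidally injective; see also \cite[Section 1]{MST}. Our results concern uniqueness only. On surfaces, conjugate points are known to cause instability \cite{MSU}.

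The local theorems of \cite{PSUZ} rest on the method of Uhlmann and Vasy \cite{UV}, and for functions they allow any smooth invertible weight. In two dimensions that statement is false, by examples of Boman \cite{Bo93,Bo11}. We use instead that the geodesic equation and the pair are polynomial in the velocity. The slope of a geodesic can therefore be made complex, although the metric is only smooth. This produces a complex surface, the twistor space, which was used by LeBrun and Mason \cite{LM} for Zoll metrics and brought into X-ray tomography by Bohr and Paternain \cite{BP}.

Our main new step is Theorem \ref{hartogs}: a first integral that is fibrewise holomorphic outside a strictly convex domain is also fibrewise holomorphic slightly inside it. We first continue the function to complex directions close to the tangent direction of the boundary. This is an edge-of-the-wedge theorem of the kind due to Airapetyan and Henkin \cite{AH}, and we prove it with the approximation formula of Baouendi and Treves \cite{BT}. We then reach all complex directions through an explicit family of Levi concave hypersurfaces. The passage from Theorem \ref{hartogs} to ray transforms uses holomorphic integrating factors, following Salo and Uhlmann \cite{SU} and \cite{PSU13}. The existence of such factors on simple surfaces \cite{BP} is the one deep result that the local proof quotes, and it is applied only on a small geodesic disc.

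We mention some further related work. The Euclidean non-Abelian problem was studied by Novikov \cite{No} and Eskin \cite{Es}. Unitary pairs in negative curvature are treated in \cite{GPSU}, simple asymptotically hyperbolic surfaces in \cite{EG}, and stability in dimensions $\geq3$ in \cite{Bohr}. For nontrapping surfaces with conjugate points, the closest results assume symmetry or analyticity. Sharafutdinov \cite{Sh} treated tensor tomography for rotationally symmetric metrics. Mazzucchelli, Salo and Tzou \cite{MST} proved injectivity on functions for real-analytic metrics and weights, and Chihara, Jathar and Railo \cite{CJR} extended this to real-analytic matrix weights. See \cite{JR} for a recent survey.

Section \ref{sec:convex} collects facts about convexity and the transport equation, and Section \ref{sec:setting} sets up the complex geometry near a boundary point. The extension theorem is proved in Section \ref{sec:hartogs}. Sections \ref{sec:local} and \ref{sec:global} contain the proofs of Theorems \ref{local} and \ref{global}. The nonlinear results are proved in Section \ref{sec:nonlinear}, and Section \ref{sec:further} records some consequences.

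\section{Convexity and the transport equation}\label{sec:convex}

From now on $M$ is a surface. For an open set $O\subset M$, let $\mathcal G_O$ be the set of $(z,v)\in SO$ whose geodesic reaches $\p M$ without leaving $O$ in at least one of the two time directions. It includes the fibres over $O\cap\p M$.

\begin{lemma}\label{convex}
Let $M$ be compact with strictly convex boundary.
\begin{enumerate}
\item[(a)] $M$ is nontrapping if and only if it carries a smooth strictly convex function.
\item[(b)] If $U$ satisfies the foliation condition, then $\mathcal G_U=SU$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is due to Betel\'u, Gulliver and Littman \cite{BGL}; see \cite[Lemma 2.2]{PSUZ}. For (b), one of $d\varphi(v)$ and $d\varphi(-v)$ is non-negative. The geodesic in that direction stays in $U$ and reaches $\p M$, by \cite[Lemma 6.1]{PSUZ}.
\end{proof}

The next lemma is a local form of \cite[Proposition 5.2]{PSU12}. The use of folds goes back to Pestov and Uhlmann \cite{PU}.

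\begin{lemma}\label{regular}
Suppose that $\p M$ is strictly convex along $O\cap\p M$. Then $\mathcal G_O$ is open. If $\A$ and $f$ are smooth on $SO$ and $I_\A f=0$ on $\mathcal M_O$, there is $u\in C^\infty(\mathcal G_O,\C^N)$ with $(X+\A)u=f$ and $u=0$ over $O\cap\p M$.
\end{lemma}

\begin{proof}
Define $u$ on each orbit by solving the equation with value zero at an end on $\p M$. If both ends are available, the two solutions agree because $I_\A f=0$. By strict convexity, nontrivial geodesic segments in $M$ meet $O\cap\p M$ transversally. The implicit function theorem then gives openness and smoothness, except at vectors tangent to $\p M$.

Near such a vector, extend $g,\A,f$ across $\p M$ and take coordinates $(t,n)\in\R\times\R^2$ with $X=\p_t$. Let $\varrho$ be a defining function of $\p M$, positive inside. At the given vector, $\varrho=\p_t\varrho=0$, $\p_t^2\varrho<0$ and $d\varrho\ne0$. So all nearby points of $SM$ lie on short orbits with both ends on $\p(SM)$, and thus belong to $\mathcal G_O$. Moreover, $(t,n)\mapsto n$ restricts on $\{\varrho=0\}$ to a Whitney fold, which identifies the two ends of each short orbit.

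Choose smooth local solutions of $(X+\A)\tilde u=f$ and $(X+\A)\tilde P=0$, with $\tilde P$ invertible. By hypothesis, $\tilde P^{-1}\tilde u$ has equal values at the two ends. Whitney's theorem on even functions \cite[Theorem C.4.4]{Ho} gives a smooth function $k(n)$ equal to $\tilde P^{-1}\tilde u$ on $\{\varrho=0\}$. Hence $u=\tilde u-\tilde Pk$ is smooth.
\end{proof}

\section{Complex geometry near a boundary point}\label{sec:setting}

\subsection{Coordinates}
Let $\p M$ be strictly convex at $z_0$, and extend the surface across $\p M$. Take Fermi coordinates $z=(x,y)$ centred at $z_0$ along the geodesic tangent to $\p M$, with $\p_y$ pointing into $M$. Then $g=J^2dx^2+dy^2$, where $J(x,0)=1$ and $J_y(x,0)=0$. Writing $v=J^{-1}\cos\theta\,\p_x+\sin\theta\,\p_y$, we have
\begin{equation}\label{X}
X=J^{-1}\cos\theta\,\p_x+\sin\theta\,\p_y+J^{-1}J_y\cos\theta\,\p_\theta .
\end{equation}
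Let $c(x)$ and $s(x)$ solve the Jacobi equation along $\{y=0\}$ with $c(0)=s'(0)=1$ and $c'(0)=s(0)=0$. Thus $cs'-c's=1$.

Let $D$ be the closed geodesic disc of radius $2\ell$ about $z_0$ in the extended surface. We take $\ell$ so small that $D$ is simple and lies in the chart, that $c>0$ on $[-2\ell,2\ell]$, and that for some $\kappa>0$
\begin{equation}\label{K}
K:=D\cap M\subset\{y\geq\kappa x^2\}.
\end{equation}

\subsection{Integrating factors}
Expand functions on $SD$ as $u=\sum_k u_k(z)e^{ik\theta}$. We call $u$ \emph{fibrewise holomorphic} over a set if $u_k=0$ on that set for all $k<0$. Let $\cH_j$ be the space of smooth functions on $SD$ with $u_k=0$ for $k<j$; the values may be scalars, vectors or matrices. Let $\Pi_-$ be the projection onto the modes $k<0$. By \eqref{X}, the operator $X$ shifts modes by $\pm1$, and $X\theta$ has only the modes $\pm1$. A function has degree $\leq m$ exactly when $u_k=0$ for $|k|>m$.

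\begin{thm}[{Bohr and Paternain \cite[Theorem 1.3]{BP}}]\label{HIF}
On the simple surface $D$, for every matrix-valued $\A\in\cH_{-1}$ there is $F\in C^\infty(SD,GL(N,\C))$ with $F,F^{-1}\in\cH_0$ and $(X+\A)F=0$.
\end{thm}

A function in $\cH_0$ extends smoothly to $D\times\{|\mu|\le1\}$ as $\sum u_k(z)\mu^k$. When $N=1$ the extension of $F$ has no zeros, so it has a logarithm. This recovers the scalar result of \cite{SU,PSU12}:
\begin{equation}\label{onto}
X:\cH_0\to\cH_{-1}\quad\text{is surjective.}
\end{equation}

\subsection{Complex slopes}
With $\mu=e^{i\theta}$, the slope of a geodesic is
\[
p=\frac{dy}{dx}=J\tan\theta=iJ\,\frac{1-\mu^2}{1+\mu^2}.
\]
The map $\mu^2\mapsto p$ takes the unit disc onto the upper half-plane $\HH$. In the coordinates $(x,y,p)$, the field $X$ is a nonzero multiple of
\[
L=\p_x+p\,\p_y+Q\,\p_p,\qquad Q=JJ_y+J^{-1}J_x\,p+2J^{-1}J_y\,p^2 .
\]
This formula makes sense for $p\in\HH$. The fields $L$ and $\p_{\bar p}$ commute, and together with their conjugates they form a frame. By the Newlander--Nirenberg theorem they span the $(0,1)$ bundle of a complex structure on $D^{\rm int}\times\HH$. This is the twistor space mentioned in the introduction. A function $H$ on an open subset is holomorphic when $LH=\p_{\bar p}H=0$.

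By a \emph{first integral} we mean a smooth solution of $Xh=0$. Suppose that a first integral $h$ is fibrewise holomorphic over an open set, and let $H=\sum h_k\mu^k$. Near $\mu=1$ we may regard $H$ as a function of $(z,p)$, with $p$ small and $\im p\geq0$. If $h$ is even in $v$, we may do so for all $p\in\HH$. In both cases $LH$ is holomorphic in $p$ and vanishes for real $p$. Hence $LH=0$, and $H$ is holomorphic on the twistor space.

We need two such functions that serve as coordinates on the space of geodesics near $\{y=0\}$. For $(z,v)$ near the orbit $\{y=\theta=0\}$, let $\sigma=(\sigma_1,\sigma_2)$ be the value of $(p,y)$ at the point where the orbit of $(z,v)$ crosses $\{x=0\}$. Inverting the linearized flow gives
\begin{equation}\label{dsigma}
\p_p\sigma=(c(x),-s(x)),\qquad \p_y\sigma=(-c'(x),s'(x))\qquad\text{when } y=p=0 .
\end{equation}
Put $\Gamma=\{|x|\leq\ell,\ y=p=0\}$. The next lemma is a variant of the transport Newlander--Nirenberg theorem of Bohr, Monard and Paternain \cite[Theorem 1.4]{BMP}. We give a direct proof of the form that we need.

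\begin{lemma}\label{zeta}
On a neighbourhood of $\Gamma$ in $\{\im p\geq0\}$ there is a smooth $\C^2$-valued map $\zeta$ with the following properties. It is holomorphic where $\im p>0$. For real $p$ it has the form $\zeta=Z(\sigma)$, where $Z$ is smooth, $Z(0)=0$ and $dZ(0)=\id$.
\end{lemma}

\begin{proof}
Let $\chi_0\in C_c^\infty(\R^2)$ have small support and equal $1$ near $0$, and put $\chi_j(\sigma)=\sigma_j\chi_0(\sigma)$ for $j=1,2$. The diameter $\{y=0\}$ meets $\p D$ transversally. Hence the functions
\[
e_j=\chi_j(\sigma)e^{i\lambda\sigma_1},\qquad j=0,1,2,\quad\lambda\geq1,
\]
extended by zero, are first integrals on $SD$. By \eqref{dsigma} and $c>0$, we have $\p_\theta\sigma_1>0$ on their supports. So for $k<0$ the $\theta$-derivative of $\lambda\sigma_1-k\theta$ is at least a fixed positive multiple of $\lambda+|k|$. Repeated integration by parts gives $\Pi_-e_j=O(\lambda^{-\infty})$ in $C^\infty(SD)$.

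The function $X\Pi_-e_j=-X(e_j-\Pi_-e_j)$ lies in $\cH_{-1}$ and is also $O(\lambda^{-\infty})$. By \eqref{onto} and the open mapping theorem for Fr\'echet spaces, it equals $Xr_j$ with $r_j\in\cH_0$ and $\|r_j\|_{C^1}=O(\lambda^{-\infty})$. Then $\tilde e_j=e_j-\Pi_-e_j+r_j$ is a first integral in $\cH_0$, and $\|\tilde e_j-e_j\|_{C^1}=O(\lambda^{-\infty})$.

For real $p$ near $\Gamma$, the map $(\tilde e_1/\tilde e_0,\tilde e_2/\tilde e_0)$ is a function of $\sigma$, and it tends to $\sigma$ in $C^1$ as $\lambda\to\infty$. Fix a large $\lambda$. The holomorphic extension of $\tilde e_0$ has no zeros near $\Gamma$, so the two quotients extend as well. Composing with a complex affine map of $\C^2$ gives the normalization.
\end{proof}

\subsection{Levi concavity}
We call a smooth real function $\psi$ on a complex surface \emph{Levi concave} at a point if, at that point, $d\psi\neq0$ and $\p\bar\p\psi(V,\bar V)<0$ for the nonzero $(1,0)$ vectors $V$ with $V\psi=0$. This is an open condition. We recall two classical facts.

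\begin{lemma}\label{levi}
Let $\psi$ be Levi concave at $o$.
\begin{enumerate}
\item[(a)] A holomorphic function on $\{\psi<\psi(o)\}$, defined near $o$, extends holomorphically to a neighbourhood of $o$.
\item[(b)] If $H$ is holomorphic near $o$ and $|H|\leq|H(o)|$ on $\{\psi\leq\psi(o)\}$ near $o$, then $H$ is constant near $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is E.~E.~Levi's extension theorem; see \cite[Chapter II]{Ra}. For (b), the zero set of the Levi polynomial contains a holomorphic disc through $o$ that lies in $\{\psi<\psi(o)\}$ except at $o$. By the maximum principle, $H$ is constant on this disc. Hence $|H|$ has a local maximum at a point of the open set $\{\psi<\psi(o)\}$, and $H$ is constant.
\end{proof}

\section{Local extension for first integrals}\label{sec:hartogs}

We keep the notation of Section \ref{sec:setting}. This section proves the following result.

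\begin{thm}\label{hartogs}
There is a neighbourhood $\Omega'$ of $z_0$ in $D$ such that every first integral $h\in C^\infty(SD)$ which is fibrewise holomorphic over $D\setminus K$ is fibrewise holomorphic over $\Omega'$.
\end{thm}

We first reduce to even functions. The even and odd parts of $h$ both satisfy the hypotheses. By \eqref{onto} there is $\phi\in\cH_0$ with $X\phi=-iX\theta$. Since $X\theta$ is odd, we may take $\phi$ even. Then $e^{i\theta+\phi}$ is an odd first integral. If $h$ is odd, then $he^{-i\theta-\phi}$ is an even first integral, and it is holomorphic on exactly the same fibres as $h$. So \emph{we assume in the rest of this section that $h$ is even}, and we regard it as a function of $(z,p)$.

\subsection{Directions near the tangent direction}

\begin{prop}\label{wedge}
There are $\delta\in(0,1)$ and an open coordinate square $\Omega\Subset D^{\rm int}$ centred at $z_0$, both independent of $h$, with the following property. There is a continuous function on $\overline\Omega\times\{|p|\leq\delta,\ \im p\geq0\}$ which is holomorphic in the interior and equals $h$ for real $p$.
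\end{prop}

\begin{proof}
We approximate $h$ by entire functions of $\zeta$ on a set where it is already defined, and then show that the approximations converge on a larger set.

\smallskip
\emph{Step 1: coordinates.} Put $\alpha=\im p$ and $\xi=\re\zeta\in\R^2$. Along $\Gamma$, the derivatives of $\zeta$ in $y$ and $\re p$ are given by \eqref{dsigma}. Its derivative in $\alpha$ is $i(c,-s)$, by the Cauchy--Riemann equation in $p$. Hence $(x,\alpha,\xi)$ are coordinates near $\Gamma$, and in these coordinates
\begin{equation}\label{eta}
\zeta=\xi+i\eta(x,\alpha,\xi),\qquad\text{with}\quad \eta=0,\quad\p_\xi\eta=0,\quad\p_\alpha\eta=(c,-s)\quad\text{on }\Gamma .
\end{equation}
On $\{\alpha=0\}$ we have $\xi=\re Z(\sigma)$, so the curves $\xi=\text{const}$ are orbits of the flow. Thus $h$ and $\eta$ do not depend on $x$ there. Write $\eta(x,0,\xi)=\eta^0(\xi)$.

We work in the box
\[
\mathcal N=\{|x|\leq\ell,\ 0\leq\alpha\leq r',\ |\xi|\leq2r\}.
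\]
Choose $r$, and then $r'$, so small that on $\mathcal N$
\begin{equation}\label{small}
\|\p_\xi\eta\|\leq\tfrac12,\qquad|\eta(x,\alpha,\xi)-\eta(x,\alpha',\xi)|\leq\tfrac r4,
\end{equation}
and that the faces $x=\pm\ell$ lie over $D^{\rm int}\setminus K$. The latter is possible by \eqref{K}. On these two faces $h$ has a smooth extension, holomorphic in $p$, which we also call $h$. So $h$ is defined on
\[
\mathcal E=\mathcal N\cap\{|\xi|\leq r\}\cap\big(\{\alpha=0\}\cup\{x=\pm\ell\}\big).
\]

\smallskip
\emph{Step 2: approximation on $\mathcal E$.} Let $\Delta_{x,\alpha}$ be the disc in $\mathcal N$ on which $x$ and $\alpha$ are fixed, oriented by $\xi$. For $\omega\in\C^2$ write $\omega^2=\omega_1^2+\omega_2^2$. Following \cite{BT}, define the entire functions
\[
h^\lambda(\omega)=\int_{\Delta_{x,0}}\Theta_\omega,\qquad
\Theta_\omega=\frac\lambda\pi\, e^{-\lambda(\omega-\zeta)^2}\,h\,d\zeta_1\wedge d\zeta_2 .
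\]
By Step 1, $h^\lambda$ does not depend on $x$. This is where we use that $h$ is a first integral over $K$ as well. We claim that $h^\lambda\circ\zeta\to h$ uniformly on $\mathcal E$ as $\lambda\to\infty$.

Let $(x,\alpha,\xi)\in\mathcal E$ and $\omega=\zeta(x,\alpha,\xi)$. We first show that
\begin{equation}\label{stokes}
h^\lambda(\omega)=\int_{\Delta_{x,\alpha}}\Theta_\omega+O(\lambda e^{-\lambda r^2/4}).
\end{equation}
This is trivial if $\alpha=0$, so let $x=\pm\ell$. On that face, $\Theta_\omega$ is $dp\wedge dy$ times a function holomorphic in $p$, so it is closed. By Stokes' theorem, the error in \eqref{stokes} is an integral over points $(x,\alpha',\xi')$ with $|\xi'|=2r$. At these points $|\xi-\xi'|\geq r$, and \eqref{small} gives $|\im(\omega-\zeta)|\leq\frac34|\xi-\xi'|$. Thus $\re(\omega-\zeta)^2\geq r^2/4$, which proves \eqref{stokes}.

In the integral over $\Delta_{x,\alpha}$, substitute $\xi'=\xi+\lambda^{-1/2}\xi''$. By \eqref{small}, the new integrand is bounded by a constant times $e^{-3|\xi''|^2/4}$. The integral therefore tends, uniformly on $\mathcal E$, to
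\[
h(x,\alpha,\xi)\,\frac1\pi\int_{\R^2}e^{-(\mathsf M\xi'')^2}\det\mathsf M\,d\xi'',\qquad\mathsf M=\id+i\p_\xi\eta(x,\alpha,\xi).
\]
The last integral equals $\pi$, by analytic continuation from real matrices near $\id$. This proves the claim.

\smallskip
\emph{Step 3: a maximum principle.} Near $0\in\C^2$ put $\rho(\omega)=\im\omega-\eta^0(\re\omega)\in\R^2$. Then $(\re\omega,\rho)$ are real coordinates. By \eqref{eta},
\[
\rho\circ\zeta=\alpha\,\nu(x,\alpha,\xi),\qquad\nu\text{ smooth},\qquad\nu=(c,-s)\text{ on }\Gamma .
\]
Up to sign, the Jacobian of $\zeta$ in these coordinates is $\alpha\det(\p_x\nu,\nu+\alpha\p_\alpha\nu)$. On $\Gamma$ the determinant equals $cs'-c's=1$. So $\zeta$ is a local diffeomorphism at the points near $\Gamma$ where $\alpha>0$.

For a constant $\Lambda$, let
\[
\psi(\omega)=\rho_1(\omega)+|\re\omega|^2-\Lambda\rho_2(\omega)^2 .
\]
At $0$ we have $d\psi=d\im\omega_1$, so the complex tangent line is spanned by $\p_{\omega_2}$. Also
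\[
4\,\p_{\omega_2}\p_{\bar\omega_2}\psi(0)=2-2\Lambda-\p_{\xi_2}^2\eta^0_1(0).
\]
Fix $\Lambda$ so large that this is negative. Then $\psi$ is Levi concave near $0$.

Choose $r''<\min(r,r')$ so small that the following hold on $\mathcal N'=\mathcal N\cap\{\alpha<r'',\ |\xi|<r''\}$. The map $\zeta$ is a local diffeomorphism where $\alpha>0$, the function $\psi$ is Levi concave on $\zeta(\mathcal N')$, and
\[
\psi\circ\zeta=\alpha\nu_1+|\xi|^2-\Lambda\alpha^2\nu_2^2\geq c_0\alpha+|\xi|^2
\]
for some $c_0>0$. The last condition can be met because $c>0$. For small $\delta_0>0$, the set $\mathcal W=\mathcal N'\cap\{\psi\circ\zeta\leq\delta_0\}$ is then a compact neighbourhood of $\Gamma$ in $\mathcal N$. We claim that every entire function $F$ satisfies
\begin{equation}\label{max}
\max_{\mathcal W}|F\circ\zeta|\leq\max_{\mathcal E}|F\circ\zeta| .
\end{equation}
Indeed, suppose that the maximum on the left is attained at a point outside $\mathcal E$. There $\alpha>0$ and $|x|<\ell$, so $\zeta$ is open near that point. Lemma \ref{levi}(b) applies at its image and shows that $F$ is constant, in which case \eqref{max} is clear.

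Apply \eqref{max} to $h^\lambda-h^{\lambda'}$. By Step 2, the functions $h^\lambda\circ\zeta$ converge uniformly on $\mathcal W$. The limit is holomorphic in the interior and equals $h$ where $\alpha=0$. Finally, $\mathcal W$ does not depend on $h$, and it contains a set of the form in the statement.
\end{proof}

\subsection{The remaining directions}
We now send the tangent direction to infinity, by using the coordinate
\[
q=-1/p=b+ia\in\HH .
\]
We have $-qL=\p_y-q\p_x+R\,\p_q$, where $R=-q^3Q(x,y,-1/q)$ is a polynomial in $q$ with smooth real coefficients. So the $(0,1)$ bundle of $Y=\Omega\times\HH$ is spanned by
\[
\Xi=\p_y-q\,\p_x+R\,\p_b,\qquad T=-2ia\,\p_{\bar q}=a(\p_a-i\p_b).
\]

\begin{lemma}\label{concave}
Given $q_0>0$, there is $\eps_0>0$ such that for $0<\eps<\eps_0$ the function
\[
\psi_\eps=y-\eps\log a
\]
is Levi concave at every point of $Y$ with $|q|\leq q_0$.
\end{lemma}

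\begin{proof}
Below, $O(\cdot)$ is uniform for $z\in\Omega$, $|q|\leq q_0$ and $0<\eps<1$. In particular it is uniform as $a\to0$. Let $\beta=\bar\p\psi_\eps$. Since $\Xi a=0$,
\[
\beta(\Xi)=1,\qquad\beta(T)=-\eps,\qquad\beta(\bar\Xi)=\beta(\bar T)=0 .
\]
So $W=T+\eps\Xi$ spans the $(0,1)$ vectors tangent to the level sets. As $\beta(W)$ and $\beta(\bar W)$ vanish identically,
\[
\p\bar\p\psi_\eps(\bar W,W)=d\beta(\bar W,W)=\beta([W,\bar W]).
\]

Because $R$ has real coefficients, $R_1=a^{-1}\im R$ is smooth up to $a=0$. Put $E_1=-2ia\,\p_b$ and $E_2=-2ia\,\p_x$. Then $T-\bar T=E_1$ and $\Xi-\bar\Xi=E_2-R_1E_1$, which gives
\[
\beta(E_1)=-\eps,\qquad\beta(E_2)=1-\eps R_1 .
\]
Using $T\bar q=-2ia$ and $\Xi a=0$, we compute
\[
[T,\bar T]=-E_1,\qquad[T,\bar\Xi]=-E_2+\overline{\p_qR}\,E_1,\qquad[\Xi,\bar T]=-E_2+(\p_qR)\,E_1,
\]
and
\[
[\Xi,\bar\Xi]=2ia\,[\Xi,\p_x-R_1\p_b]=O(1)E_1+O(1)E_2 .
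\]
Adding the four terms gives
\[
\beta([W,\bar W])=\eps+\eps\big(-2+O(\eps)\big)+O(\eps^2)=-\eps+O(\eps^2).\qedhere
\]
\end{proof}

\begin{rem*}
For the Euclidean metric, $q$ and $x+qy$ are holomorphic coordinates with imaginary parts $a$ and $ay$. The set $\{\psi_\eps>t\}$ is then the tube over the epigraph of the strictly convex function $a\mapsto ta+\eps a\log a$.
\end{rem*}

Let $q_0=1/\delta$ and
\[
\cK=\{(z,q)\in Y:\ z\in K,\ |q|\leq q_0\},
\]
a closed subset of $Y$. By hypothesis, $h$ has a bounded holomorphic extension to $(\Omega\setminus K)\times\HH$. By Proposition \ref{wedge}, it has one to $Y\cap\{|q|>q_0\}$. On each fibre of the overlap the two extensions have the same boundary values along a real interval, so they agree. We obtain a bounded holomorphic function $H$ on $Y\setminus\cK$.

Fix $t_*>0$ with $\{\kappa x^2\leq y\leq2t_*\}\subset\Omega$, and put $\Omega'=\Omega\cap\{y<t_*\}$. This is a neighbourhood of $z_0$ that does not depend on $h$.

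\begin{prop}\label{sweep}
The restriction of $H$ to $(\Omega'\times\HH)\setminus\cK$ extends to a bounded holomorphic function on $\Omega'\times\HH$.
\end{prop}

\begin{proof}
Fix $\eps\in(0,\eps_0)$ with $\eps\log q_0\leq t_*$, and let $Y_t=\{\psi_\eps<t\}$. The fibre of $Y_t$ over $z$ is the half-plane $\{a>e^{(y-t)/\eps}\}$. On $\cK\cap\{\psi_\eps\leq t_*\}$ we have
\[
\kappa x^2\leq y\leq2t_*,\qquad a\geq e^{-t_*/\eps},\qquad|q|\leq q_0 .
\]
Hence this set is compact.

Call $t\leq t_*$ \emph{good} if there is a holomorphic function $H_t$ on $Y_t$ that equals $H$ on $Y_t\setminus\cK$. Such a function is unique, by the identity theorem on each fibre. All $t\leq-\eps\log q_0$ are good, since $Y_t$ then misses $\cK$. By uniqueness, the supremum $t$ of the good values is itself good. We show that $t=t_*$.

Suppose that $t<t_*$. Use $n=(x,y,b)$ and $\psi_\eps$ as global coordinates, so that $Y=(\Omega\times\R)\times\R$. The set $\Sigma=\{n:(n,t)\in\cK\}$ is compact. By Lemmas \ref{concave} and \ref{levi}(a), there are $t'\in(t,t_*)$ and open balls $V_1,\dots,V_k$ covering $\Sigma$ such that $H_t$ extends holomorphically from $V_j\times(-\infty,t)$ to $V_j\times(-\infty,t')$ for each $j$. Let $V_0$ be the complement of a compact neighbourhood of $\Sigma$ contained in $V_1\cup\dots\cup V_k$. By the compactness noted above, $V_0\times[t,t')$ misses $\cK$ once $t'$ is close enough to $t$. So $H$ itself provides the same kind of extension over $V_0$.

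Every component of $(V_i\cap V_j)\times(-\infty,t')$ meets $Y_t$. The extensions therefore agree on overlaps and define a holomorphic function on $Y_{t'}$. Each fibre of $Y_{t'}\setminus\cK$ is either a half-plane $\{a>a_0\}$ or a set $\{a>a_0,\ |q|>q_0\}$. It is connected and meets $Y_t$, so the new function equals $H$ on it. Thus $t'$ is good, which is a contradiction.

Next we show that
\begin{equation}\label{bound}
|H_{t_*}|\leq\sup_{Y\setminus\cK}|H| .
\end{equation}
If this fails, then for some $t<t_*$ the supremum of $|H_{t_*}|$ over $\{\psi_\eps\leq t\}$ exceeds the right side. That supremum is then attained in the compact set $\cK\cap\{\psi_\eps\leq t\}$. By Lemmas \ref{concave} and \ref{levi}(b), $H_{t_*}$ is constant on the connected set $Y_{t_*}$. But then \eqref{bound} holds after all.

Finally let $\eps\to0$. Over $\Omega'$ the half-planes $\{a>e^{(y-t_*)/\eps}\}$ increase to $\HH$. The extensions for different $\eps$ agree, by the identity theorem on the fibres, and the bound \eqref{bound} does not depend on $\eps$.
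\end{proof}

\begin{proof}[Proof of Theorem \ref{hartogs}]
Let $H$ now denote the extension to $\Omega'\times\HH$. It remains to identify its boundary values. By Fatou's theorem and dominated convergence, $H(z,b+ia)$ tends to a bounded function $H^*(z,b)$ as $a\to0$, almost everywhere and in $L^1_{\rm loc}(\Omega'\times\R)$.

The field $\Xi$ is tangent to the slices $a=\text{const}$, and its coefficients are smooth up to $a=0$. Passing to the limit in $\Xi H=0$ gives $\Xi_0H^*=0$ in the sense of distributions, where
\[
\Xi_0=\p_y-b\,\p_x+R(x,y,b)\,\p_b .
\]
This real vector field is a multiple of $X$, so $\Xi_0h=0$ as well. Hence the support of $H^*-h$ in $\Omega'\times\R$ is invariant under the local flow of $\Xi_0$.

By construction, this support lies in $K\times[-q_0,q_0]$. Its intersection with $\{y\leq y_0\}$ is therefore compact for every $y_0<t_*$. If the support were nonempty, $y$ would attain a minimum on it, which is impossible because $\Xi_0y=1$. Thus $H^*=h$ almost everywhere.

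So for almost every $z\in\Omega'$, the function $h(z,\cdot)$ is the boundary value of a bounded holomorphic function of $q$, and hence of $\mu$. Its negative Fourier coefficients vanish. By continuity they vanish for all $z\in\Omega'$.
\end{proof}

\section{Local uniqueness for the attenuated ray transform}\label{sec:local}

We now apply Theorem \ref{hartogs} to the transport equation. The boundary condition in the next proposition is chosen so that the result can also be used on convex curves in the interior.

\begin{prop}\label{degree}
Let $\p M$ be strictly convex at $z_0$ and let $O$ be an open neighbourhood of $z_0$ in $M$. There is a neighbourhood $O'\subset O$ of $z_0$ with the following property. Let $\A$ be a pair in $O$, let $m\geq0$, and let $u\in C^\infty(SO,\C^N)$. Suppose that $(X+\A)u$ has degree $\leq m$ over $O$, and that $u$ has degree $\leq m-1$ over $O\cap\p M$. Then $u$ has degree $\leq m-1$ over $O'$.
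\end{prop}

\begin{proof}
Choose $D$ as in Section \ref{sec:setting} with $K\subset O$, and extend the pair smoothly to $D$. It suffices to show that $u_k=0$ for $k\leq-m$ over $\Omega'\cap M$. Indeed, replacing $x$ by $-x$ exchanges the modes $k$ and $-k$, and we can intersect the two neighbourhoods.

Let $F$ be given by Theorem \ref{HIF} for the attenuation $\A-i(m-1)(X\theta)\,\id\in\cH_{-1}$. Over $K$ put
\[
\tilde u=F^{-1}e^{i(m-1)\theta}u,\qquad w=\Pi_-\tilde u .
\]
Then
\[
X\tilde u=F^{-1}e^{i(m-1)\theta}(X+\A)u
\]
has no modes below $-1$. Neither has $X(\tilde u-w)$. On the other hand, $Xw$ has no modes above $0$. Hence $Xw$ has only the modes $-1$ and $0$. Over $\p M$ the function $\tilde u$ is fibrewise holomorphic, so $w=0$ there.

We claim that $w$ vanishes to infinite order over $\p M$. Let $\varrho$ be a boundary defining function, and suppose that $w=\varrho^jw'$ with $j\geq1$ and $w'$ smooth. The smooth function
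\[
\varrho^{1-j}Xw=j(X\varrho)w'+\varrho Xw'
\]
has the form $c_1(z)+c_2(z)e^{-i\theta}$. For $z\in\p M$ it vanishes at the two opposite unit vectors tangent to $\p M$, so $c_1(z)=c_2(z)=0$. Thus $(X\varrho)w'=0$ over $\p M$. This forces $w'=0$ there, and the claim follows by induction.

So $w$ extends by zero to a smooth function on $SD$, and $Xw\in\cH_{-1}$. By \eqref{onto} there is $\phi\in\cH_0$ with $X\phi=Xw$. The components of $h=w-\phi$ are first integrals on $SD$, and they are fibrewise holomorphic over $D\setminus K$. Theorem \ref{hartogs} gives $w=\Pi_-h=0$ over $\Omega'$. Therefore $e^{i(m-1)\theta}u=F\tilde u$ is fibrewise holomorphic over $\Omega'\cap M$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Shrink $O$ so that $\p M$ is strictly convex along $O\cap\p M$. By Lemma \ref{regular}, the set $\mathcal G_O$ is open. It contains the fibre over $z_0$, so it contains $SO_1$ for some open neighbourhood $O_1$ of $z_0$. The same lemma gives a smooth solution of $(X+\A)u=f$ on $SO_1$ that vanishes over $\p M$. Now apply Proposition \ref{degree} in $O_1$.
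\end{proof}

\section{Global uniqueness for the attenuated ray transform}\label{sec:global}

We strip layers along the level sets of the convex function, as in \cite{UV,PSUZ}. Here the solution of the transport equation is available on all of $SU$ from the start, so no gluing is needed.

\begin{proof}[Proof of Theorem \ref{global}]
By Lemmas \ref{convex}(b) and \ref{regular}, there is $u\in C^\infty(SU,\C^N)$ with $(X+\A)u=f$ and $u=0$ over $U\cap\p M$. Consider the open set of points $z\in U$ at which $u(z,\cdot)$ does not have degree $\leq m-1$, and let $\mathcal Z$ be its closure in $U$. By Proposition \ref{degree}, $\mathcal Z$ does not meet $\p M$.

Suppose that $\mathcal Z\neq\emptyset$. It has interior points, and $\varphi$ is not constant on any open set, so $\sup_{\mathcal Z}\varphi>\inf_U\varphi$. By the foliation condition, $\varphi|_{\mathcal Z}$ attains its maximum at some point $z_0$, which is an interior point of $M$.

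If $d\varphi(z_0)=0$, then $z_0$ is a strict local minimum of $\varphi$ and hence an isolated point of $\mathcal Z$. The closure of an open set has no such points. So $d\varphi(z_0)\neq0$, and near $z_0$ the set $M'=\{\varphi\leq\varphi(z_0)\}$ is a surface with smooth strictly convex boundary.

The function $u$ has degree $\leq m-1$ over $U\setminus M'$. By continuity, the same holds over $\p M'$ near $z_0$. Proposition \ref{degree} is a local statement, so it applies to $M'$. It shows that $u$ has degree $\leq m-1$ over a full neighbourhood of $z_0$. This contradicts $z_0\in\mathcal Z$.

The last assertion of the theorem follows from Lemma \ref{convex}(a).
\end{proof}

\section{The nonlinear problem}\label{sec:nonlinear}

We prove Theorem \ref{main} together with its local and partial data versions. The reduction to the linear problem is the pseudo-linearization of \cite[Section 8]{PSU12} and \cite[Section 7]{PSUZ}.

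\begin{thm}\label{nonlinear}
Let $(M,g)$ be a compact surface with boundary, and let $(A,\Phi)$ and $(B,\Psi)$ be two pairs.
\begin{enumerate}
\item[(a)] Let $\p M$ be strictly convex at $z_0$ and let $O$ be an open neighbourhood of $z_0$. If $C_{A,\Phi}=C_{B,\Psi}$ on $\mathcal M_O$, then \eqref{gauge} holds, with $G$ smooth, in a neighbourhood $O'$ of $z_0$ that does not depend on the pairs.
\item[(b)] Let $\p M$ be strictly convex and let $U$ satisfy the foliation condition. If $C_{A,\Phi}=C_{B,\Psi}$ on $\mathcal M_U$, then \eqref{gauge} holds in $U$, with $G$ smooth.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\A=A+\Phi$ and $\B=B+\Psi$. The formula $\hat\A u=\A u-u\B$ defines a pair acting on $\C^{N\times N}$. Along a geodesic on which the scattering data agree, the matrix $P_\A P_\B^{-1}-\id$ vanishes at both ends and solves
\[
\dot u+\hat\A u=\B-\A .
\]
So $I_{\hat\A}(\B-\A)$ vanishes on $\mathcal M_O$ in case (a) and on $\mathcal M_U$ in case (b).

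Apply Theorem \ref{local} or Theorem \ref{global} with $m=1$. We get a smooth matrix function $u$ on $O'$ or $U$, independent of $v$, which vanishes on $\p M$ and satisfies $(X+\hat\A)u=\B-\A$. Then $G=\id+u$ solves
\begin{equation}\label{G}
XG+\A G-G\B=0 .
\end{equation}
The odd and even parts of this equation are $dG+AG=GB$ and $\Phi G=G\Psi$.

It remains to show that $G$ is invertible. Every point of its domain lies on a geodesic segment in that domain starting on $\p M$. In case (b) this is Lemma \ref{convex}(b). In case (a) we arrange it by shrinking $O'$ to a rectangle in boundary normal coordinates. Along such a segment, \eqref{G} and uniqueness for linear ODEs give $G=P_\A P_\B^{-1}$, which is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{alldim}]
By Lemma \ref{convex}(a), we may take $U=M$ in Theorem \ref{nonlinear}(b). This proves Theorem \ref{main}, and also the corollary in dimension two. In dimensions $\geq3$ the corollary is \cite[Theorem 1.1]{PSUZ}. The existence of a strictly convex function in non-negative curvature is \cite[Lemma 2.1(c)]{PSUZ}.
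\end{proof}

\section{Further consequences}\label{sec:further}

In this section $(M,g)$ is a compact nontrapping surface with strictly convex boundary.

\subsection{Tensor tomography}

\begin{cor}
Let $f$ be a smooth symmetric $m$-tensor on $M$ whose integrals over all maximal geodesics vanish. If $m=0$, then $f=0$. If $m\geq1$, then $f$ is the symmetrized covariant derivative of a smooth symmetric $(m-1)$-tensor that vanishes on $\p M$.
\end{cor}

\begin{proof}
Theorem \ref{global} with $\A=0$ gives $f=Xu$, where $u$ has degree $\leq m-1$ and vanishes over $\p M$. This settles the case $m=0$. Since $X$ reverses parity in $v$, we may replace $u$ by its part of parity $(-1)^{m-1}$. That part is induced by a symmetric $(m-1)$-tensor, on which $X$ acts as the symmetrized covariant derivative.
\end{proof}

\subsection{Structure groups and quantum state tomography}
Suppose that both pairs in Theorem \ref{main} take values in the Lie algebra of a closed subgroup of $GL(N,\C)$. The formula $G=P_\A P_\B^{-1}$ shows that $G$ takes values in that subgroup.

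This applies to the model of quantum state tomography in \cite[Section 8.1]{PSUZ}. There a state evolves along each geodesic by $i\dot\psi=\mathsf H(\gamma,\dot\gamma)\psi$, where the Hamiltonian $\mathsf H$ has degree $\leq1$. Let $\mathsf H_1$ and $\mathsf H_2$ be smooth Hermitian Hamiltonians of this kind with the same evolution operators between boundary points. Applying Theorem \ref{main} to the pairs $i\mathsf H_1$ and $i\mathsf H_2$ gives
\[
\mathsf H_2=G^{-1}\mathsf H_1G-iG^{-1}XG
\]
for a smooth map $G:M\to U(N)$ with $G|_{\p M}=\id$.

\end{document}
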